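\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\SOL}{\mathscr{S}}
\newcommand{\EPS}{\varepsilon}
\newcommand{\RHO}{\varrho}
\newcommand{\LS}{\leqslant}
\newcommand{\GS}{\geqslant}
\DeclareMathOperator{\DIST}{dist}
\DeclareMathOperator*{\ESSSUP}{ess\,sup}
\numberwithin{equation}{section}

\title[Sticky Particles in Several Dimensions]{The Kinetic Limit of Sticky
Particles in Several Dimensions for All Times and Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

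\begin{document}

\begin{abstract}
On the line, large systems of sticky particles converge to solutions of the
pressureless gas dynamics equations. We study the many-particle limit in
dimension $d\GS2$, for balls that move freely and coalesce on contact. Only
the initial data are random. In the Boltzmann--Grad scaling we prove that the
empirical measure approaches the set of weak solutions of the nonlinear
Smoluchowski--Boltzmann equation. This holds for all times and large data, with
no regularity assumption on the limit. If a regular solution exists, then it is
the limit. We also give smooth data for which the balls fail to converge to the
sticky solution given by the projection formula, for every choice of radii with
vanishing volume fraction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:I}

The pressureless gas dynamics equations
\begin{equation}\label{E:PGD}
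  \left.\begin{aligned}
    \partial_t\RHO+\nabla\cdot(\RHO v)&=0\\
    \partial_t(\RHO v)+\nabla\cdot(\RHO v\otimes v)&=0
  \end{aligned}\right\}
  \quad\text{in $[0,\infty)\times\R^d$}
\end{equation}
are meant to describe a large number of free particles that stick together when
they collide; see \cite{Z}. For $d=1$ this interpretation is a theorem. Finite
particle systems converge to a solution of \eqref{E:PGD}, as shown by Brenier
and Grenier \cite{BG}, and Natile and Savar\'e \cite{NS} found that the limit
is transported by
\begin{equation}\label{E:PROJ}
  X_t=\mathsf{P}_{\mathcal C}(\bar X+t\bar V),
\end{equation}
where $\mathsf{P}_{\mathcal C}$ is the metric projection onto the cone of
monotone maps. Cavalletti, Sedjro, and Westdickenberg \cite{CSW} proved without
using particles that \eqref{E:PROJ} yields a solution.

For $d\GS2$ the situation is different. Bressan and Nguyen \cite{BN} showed
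that sticky solutions need neither exist nor be unique. Bianchini and Daneri
\cite{BD} showed that for a comeager set of data no collision ever occurs. To
have collisions one must give the particles a size. We therefore consider about
$N$ balls of radius $\EPS$ and unit mass. They move on straight lines, and two
balls that touch are replaced by one, with the same total mass, momentum, and
volume. This is the ballistic aggregation model of Carnevale, Pomeau, and Young
\cite{CPY}. The question is which equation describes it as $N\to\infty$.

In the Boltzmann--Grad scaling $N\EPS^{d-1}=\lambda$, the expected answer is
the Smoluchowski--Boltzmann equation for the densities $f_m(t,x,v)$ of balls of
mass $m\in\N$:
\begin{equation}\label{E:SB}
  (\partial_t+v\cdot\nabla_x)f_m=Q_m(f,f)-f_mL_m(f).
\end{equation}
The gain term and the loss rate are defined by
\begin{align*}
  \int Q_m(f,h)\varphi\,dv&:=\frac12\sum_{k+l=m}\iint
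    B_{kl}(v-w)f_k(v)h_l(w)\,\varphi\Big(\frac{kv+lw}{m}\Big)\,dv\,dw,\\
  L_m(f)(v)&:=\sum_{l\GS1}\int B_{ml}(v-w)f_l(w)\,dw,
\end{align*}
where, with $c_d$ the volume of the unit ball of $\R^{d-1}$,
$$
  B_{kl}(u):=\lambda c_d\,\sigma_{kl}|u|,\qquad
  \sigma_{kl}:=(r_k+r_l)^{d-1},\qquad r_m:=m^{1/d}.
$$
Formally, the mass and momentum densities of $f$ satisfy \eqref{E:PGD} with an
additional stress, which is the local covariance of the velocities. Global weak
solutions of equations of this type were constructed by Escobedo,
Lauren\c{c}ot, and Mischler \cite{ELM}.

Coagulation equations have been derived from random dynamics, such as Markov
jump processes \cite{No} or Brownian particles \cite{HR}. For deterministic
dynamics, two results are closest to ours. Nota and Vel\'azquez \cite{NV}
derive a linear equation for one ball that absorbs fixed random obstacles.
Matthies and Theil \cite{MT} treat balls that annihilate on contact, for which
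no trajectory is ever deflected and there is no gain term. We know of no
derivation of \eqref{E:SB} from coalescing balls, even for short times. For
elastic balls, the Boltzmann equation was derived by Lanford \cite{La} for short
times, and by Deng, Hani, and Ma \cite{DHM} for as long as a regular solution is
assumed to exist.

Our main result, Theorem~\ref{T:MAIN}, derives \eqref{E:SB} in every dimension
$d\GS2$, \emph{for all times, for large data, and with no hypothesis on the
solution}: the distance from the empirical measure to the set of weak solutions
tends to zero in probability. Theorem~\ref{T:UNIQ} shows that there is only one
weak solution as long as a local moment is controlled. This is always so for
short times, and it is so for all times in the spatially homogeneous setting of
\cite{CPY}. One might expect to recover sticky solutions of \eqref{E:PGD} by
taking larger balls, with $N\EPS^{d-1}\to\infty$. Theorem~\ref{T:FAIL} gives
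smooth data for which the natural sticky solution is not the limit, however the
radii are chosen subject to $N\EPS^d\to0$.

The proof of Theorem~\ref{T:MAIN} uses no series expansion. We fix one
realization of the system and introduce the density $g^N$ of those coalescence
histories that could be added to it without touching any of its balls. Since a
contact cannot influence the past, a second moment computation shows that the
empirical measure is close to $g^N$. It also shows that the empirical measure
of collisions is close to a \emph{product} of two copies of $g^N$. The function
$g^N$ oscillates rapidly, but it is bounded and has bounded variation along
straight lines. Velocity averaging therefore lets us pass to the limit in the
product.

Several ingredients have a history. The function $g^N$ is a conditional
intensity in the sense of Papangelou, and the second moment identity is of the
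kind used for residuals of point processes \cite{BMP}. Collision histories have
been viewed as Gibbs point processes for hard spheres in \cite{BGSS} and for
Markovian coagulation in \cite{AKLP}. Velocity averaging goes back to
\cite{GLPS}, and Rezakhanlou \cite{R} applied it to particles with random
collisions.

\section{Compactness of Velocity Averages}\label{S:AV}

Throughout the paper $d\GS2$, the domain $\Omega$ is either $\R^d$ or
$\T^d=\R^d/\mathbb{Z}^d$, and $\Gamma:=\Omega\times\R^d$. The letter $n$
denotes a unit vector and $dn$ the surface measure, so that
$\int(u\cdot n)_+\,dn=c_d|u|$. For a function $g$ on $\R\times\Gamma$ we write
$$
  (S_sg)(t,x,v):=g(t+s,x+sv,v).
$$
We need the following form of the averaging lemma of \cite{GLPS}.

\begin{proposition}\label{P:AV}
Let $g^j,h^j$ be functions on $\R\times\Gamma$ that vanish for $t\notin[0,T]$.
Suppose that each of them satisfies, with fixed $C,\beta>0$,
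\begin{equation}\label{E:CLASS}
  0\LS g\LS Ce^{-\beta|v|^2},\qquad \|g\|_{L^1}\LS C,\qquad
  \|S_sg-g\|_{L^1}\LS C|s|\quad\text{for all $s$.}
\end{equation}
Suppose that $g^j\to g$ and $h^j\to h$ weak* in $L^\infty$, and that
$\delta_j\to0$. If $\psi(x,v,w)$ is bounded, continuous, and compactly
supported in $x$, then
\begin{multline*}
  \int\psi\,\big((v-w)\cdot n\big)_+\,g^j(t,x,v)\,h^j(t,x+\delta_jn,w)
    \,dn\,dv\,dw\,dx\,dt\\
  \longrightarrow c_d\int\psi\,|v-w|\,g(t,x,v)\,h(t,x,w)\,dv\,dw\,dx\,dt.
\end{multline*}
\end{proposition}

\begin{proof}
Let $g$ satisfy \eqref{E:CLASS} and put $g_r:=r^{-1}\int_0^rS_sg\,ds$. Then
$\|g\|_{L^2}\LS C$ and $\|g-g_r\|_{L^2}\LS C\sqrt r$. The Fourier transform of
$g_r$ in $(t,x)$ is that of $g$ times a multiplier of modulus at most
$\min\{1,2/(r|\xi_0+\xi\cdot v|)\}$. As a function of $v$, this multiplier
tends to zero in $L^2_{\mathrm{loc}}$ when $|\xi_0|+|\xi|\to\infty$. Fix
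$\chi\in C_c(\R^d)$. Choosing $r$ small and using the Cauchy--Schwarz
inequality in $v$, we see that the high frequencies of $\int\chi g\,dv$ are
small in $L^2$, uniformly in $g$. Hence $\int\chi g^j\,dv$ and
$\int\chi h^j\,dv$ converge strongly in $L^2_{\mathrm{loc}}(\R\times\Omega)$.

By the Gaussian bound we may cut off large $v$ and $w$. We then approximate
$\psi\,((v-w)\cdot n)_+$ uniformly by finite sums of continuous products
$\chi_0(x,n)\chi_1(v)\chi_2(w)$ supported in a fixed compact set. Each product
leads to a pairing of two strongly convergent averages, and the shift by
$\delta_jn$ does not affect its limit.
\end{proof}

\section{Sticky Spheres}\label{S:SS}

Fix $\EPS>0$. A \emph{configuration} is a finite set $\omega\subset\Gamma$,
whose elements are the initial positions and velocities of \emph{monomers}. A
\emph{particle} is a subset $\eta\subset\omega$ together with a state
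$(x,v,m)\in Z:=\Gamma\times\N$, where $m=|\eta|$. It occupies the closed ball
with center $x$ and radius $\EPS r_m$. Initially every monomer is a particle.
Particles move with constant velocity until two balls intersect. These two
\emph{merge}: they are replaced by their union, according to
$$
  (x,v,k),\ (y,w,l)\ \longmapsto\
  \Big(x+\frac{l}{k+l}(y-x),\ \frac{kv+lw}{k+l},\ k+l\Big).
$$
On the torus $y-x$ is a shortest representative, selected by a fixed measurable
rule.

Several pairs may intersect at the same time, and a new ball may intersect
further ones. To cover these cases we fix a Borel total order on the finite
subsets of $\Gamma$. We merge the intersecting pair whose union comes first, and
repeat until all balls are disjoint. The order plays no role in our results. As
each merging lowers the number of particles, the evolution is defined for all
$\omega$ and all $t\GS0$.

A particle is \emph{present} at time $t$ if it exists before, between, or after
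the mergings at that time. Let $K_t(\omega)$ be the union of the balls present
at time $t$. Let $K_{t-}(\omega)$ be the union of those that exist before the
mergings, with the convention $K_{0-}(\omega):=\emptyset$. We denote by
$E(\omega)$ the set consisting of $0$ and all merging times. The set
$\{(t,x)\colon x\in K_t(\omega)\}$ is a finite union of closed tubes, so we can
define
$$
  \tau(\omega,\omega'):=\min\big\{t\GS0\colon
    K_t(\omega)\cap K_t(\omega')\neq\emptyset\big\}\in[0,\infty].
$$
Here $\omega$ and $\omega'$ evolve separately.

\begin{lemma}\label{L:LOCAL}
Let $\omega,\omega'$ be disjoint. For $t<\tau(\omega,\omega')$ the evolution of
$\omega\cup\omega'$ is the superposition of those of $\omega$ and $\omega'$.
Moreover, $\tau(\omega,\omega')$ is the first time at which, in the evolution
of $\omega\cup\omega'$, a present particle containing a monomer of $\omega$
intersects one (possibly itself) containing a monomer of $\omega'$.
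\end{lemma}

\begin{proof}
Call the two times $\tau$ and $\tau'$. Suppose that superposition holds before
time $t$, and that $t<\tau$ or $t<\tau'$. We go through the mergings at time
$t$ one by one. At each stage no particle of $\omega$ intersects one of
$\omega'$, and the first intersecting pair of the joint system is also the
first of its own subsystem. Hence the particles present at time $t$ are exactly
those of the separate evolutions, and neither kind of contact occurs at time
$t$. By induction over the merging times, superposition holds before
$\min\{\tau,\tau'\}$. The same argument at that time excludes $\tau\neq\tau'$.
\end{proof}

A merging makes a ball jump and grow. The next lemma shows that little volume
is covered in this way. We write $K^k_t$ and $K^k_{t-}$ for the closed
$\EPS r_k$-neighborhoods of $K_t$ and $K_{t-}$, and we put
$$
  W(\omega):=\EPS^d|\omega|\log(2+|\omega|).
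$$

\begin{lemma}\label{L:VOL}
For every configuration $\omega$ and every $k\in\N$ we have
$$
  \sup_{t\GS0}|K^k_t(\omega)|
  +\sum_{t\in E(\omega)}\big|K^k_t(\omega)\setminus K^k_{t-}(\omega)\big|
  \LS C_kW(\omega).
$$
\end{lemma}

\begin{proof}
Enlarge all radii by $\EPS r_k$. A ball of mass $m$ then has volume at most
$C_k\EPS^dm$. Thus the monomers, or the balls that exist before the mergings at
any one time, cover at most $C_k\EPS^d|\omega|$. Consider a merging of masses
$p\GS q$. The new center is within $2\EPS qr_p/p$ of the center of the heavier
partner, and $r_{p+q}\LS r_p+qr_p/p$. The part of the new ball outside the
heavier one therefore has volume at most
$$
  C\EPS^d(4r_p+r_k)^{d-1}\,qr_p/p\LS C_k\EPS^dq.
$$
A monomer belongs to the lighter partner at most $\log_2|\omega|$ times, since
the mass of its particle at least doubles each time. So the sum of $q$ over all
mergings is at most $|\omega|\log_2|\omega|$, and both bounds follow.
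\end{proof}

We will also use Boltzmann's collision cylinder. Let $v\neq w$. An
\emph{impact} at distance $\delta$ of the lines $x+tv$ and $y+tw$ is a pair
$(t,n)$ such that $y+tw=x+tv+\delta n$ and $(v-w)\cdot n\GS0$. By the area
formula, for Borel functions $F\GS0$,
\begin{multline}\label{E:FLUX}
  \int_\Omega\sum_{\text{impacts}}F(t,n,y)\,dy\\
  =\delta^{d-1}\iint F\big(t,n,x+t(v-w)+\delta n\big)
    \big((v-w)\cdot n\big)_+\,dn\,dt.
\end{multline}
For balls of masses $k$ and $l$ we always take $\delta=\EPS(r_k+r_l)$.

\section{Kinetic Limit}\label{S:KL}

Fix $\lambda,\beta>0$ and a Borel function $\bar f$ on $\Gamma$ with
\begin{equation}\label{E:DATA}
  0\LS\bar f(x,v)\LS a(x)e^{-\beta|v|^2},
  \quad\text{where $a$ is bounded and integrable.}
\end{equation}
Let $\omega$ be a Poisson point process on $\Gamma$ with intensity $N\bar f$,
and let $N\EPS^{d-1}=\lambda$. The empirical measure is
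$\mu^N_t:=N^{-1}\sum\delta_{(x,v,m)}$, where the sum runs over the particles
that exist after the mergings at time $t$.

We denote by $\SOL$ the set of global \emph{weak solutions} of \eqref{E:SB}.
These are the sequences of nonnegative $f_m\in C([0,\infty),L^1(\Gamma))$ with
the following properties. We have $f_1(0)=\bar f$ and $f_m(0)=0$ for $m\GS2$.
For every $T$ we have $f_m\LS C_{m,T}e^{-\beta|v|^2}$ on $[0,T]$. For all $t$,
\begin{equation}\label{E:MOM}
  \sum_mm\int_\Gamma\Phi f_m(t)\LS\int_\Gamma\Phi\bar f
  \quad\text{for $\Phi=1$ and $\Phi=e^{\beta|v|^2/2}$.}
\end{equation}
Finally, \eqref{E:SB} holds in distributions. The bounds imply that both terms
on its right-hand side are in $L^\infty([0,T],L^1(\Gamma))$, so \eqref{E:SB} is
equivalent to its integrated form along characteristics. We regard $f(t)$ as a
measure on $Z$.

Let $(\varphi_j)$ be a dense sequence in $C^1_c(Z)$ in which every term occurs
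infinitely often. Vague convergence, locally uniformly in time, is measured by
$$
  \DIST(\mu,f):=\sum_j2^{-j}\min\Big\{1,\
    \sup_{t\LS j}|\langle\mu_t-f(t),\varphi_j\rangle|\Big\}.
$$

\begin{theorem}[Global Kinetic Limit]\label{T:MAIN}
Let $d\GS2$ and $\lambda>0$, and let $\bar f$ satisfy \eqref{E:DATA}. Then
$\SOL$ is not empty, and
$$
  \inf_{f\in\SOL}\DIST(\mu^N,f)\longrightarrow0
  \quad\text{in probability as $N\to\infty$.}
$$
\end{theorem}

\begin{remark}
We neither assume nor claim that weak solutions are unique, or that they
conserve mass, for all times. If a positive fraction of the monomers ends up in
balls whose mass diverges with $N$, then \eqref{E:SB} continues to describe the
other balls. Uniqueness and conservation of mass are discussed in
Section~\ref{S:U}.
\end{remark}

We first define the coalescence histories mentioned in the introduction. A
single monomer is a \emph{tree} with birth time $b=0$. Recursively, a disjoint
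union $\eta=\eta_1\cup\eta_2$ of two trees is a tree if
\begin{equation}\label{E:TREE}
  \max\{b(\eta_1),b(\eta_2)\}<\tau(\eta_1,\eta_2)<\infty,
\end{equation}
and then $b(\eta):=\tau(\eta_1,\eta_2)$. By Lemma~\ref{L:LOCAL}, a tree that
evolves alone becomes a single ball at time $b(\eta)$, which we call its
\emph{final ball}. The last merging joins $\eta_1$ and $\eta_2$, so the pair
$\{\eta_1,\eta_2\}$ is determined by $\eta$.

Let $\nu_m$ be the measure $N^{m-1}\bar f^{\otimes m}/m!$, viewed as a measure
on configurations and restricted to trees. Counting the ways to split $m$
monomers gives, for $m\GS2$,
\begin{equation}\label{E:REC}
  \int F\,d\nu_m=\frac N2\sum_{k+l=m}\ \iint_{\text{\eqref{E:TREE} holds}}
    F(\eta_1\cup\eta_2)\,\nu_k(d\eta_1)\,\nu_l(d\eta_2).
\end{equation}

In the lemmas below we fix $M\in\N$ and $T>0$ and consider only trees with
$|\eta|\LS M$ and $b(\eta)\LS T$. We write $\nu$ for the restriction of
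$\sum_m\nu_m$ to these trees, and we take $N$ so large that $8\EPS r_M\LS1$.
Constants may depend on $M,T$ and on the data, but not on $N$ or $\omega$. The
multivariate Mecke formula (Theorem~4.4 in \cite{LP}) states that, for
$F\GS0$,
\begin{equation}\label{E:MECKE}
  \E\,\frac1N\sum_{\text{trees }\eta\subset\omega}F(\eta,\omega\setminus\eta)
  =\E\int F(\eta,\omega)\,\nu(d\eta).
\end{equation}
The same formula holds for pairs of disjoint trees, with $N^{-2}$ and
$\nu\otimes\nu$. Note also that
\begin{equation}\label{E:EW}
  \E W(\omega)\LS C\EPS^dN\log N=C\lambda\EPS\log N\longrightarrow0.
\end{equation}

Adding the same $(x,v)\in\Gamma$ to all monomers of a tree shifts its evolution
by $x+tv$. Every tree can thus be written uniquely as $\eta=\theta+(x,v)$, where
$\theta$ is a tree whose final ball rests at the origin. We call $\theta$ the
\emph{shape} of $\eta$. The final ball of $\eta$ then has center $x+tv$. Since
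Lebesgue measure on trees is invariant under these translations, uniqueness of
Haar measure gives a measure $\kappa_m$ on shapes, independent of $\bar f$, with
\begin{equation}\label{E:SHAPE}
  \nu_m(d\eta)=\bar f^{\otimes m}\big(\theta+(x,v)\big)
    \,dx\,dv\,\kappa_m(d\theta).
\end{equation}
Let $e(\eta)$ be the sum of the squared speeds of the monomers in $\eta$. Then
$e(\eta)=m|v|^2+e(\theta)$. If $x_\theta$ is the position of one selected
monomer of $\theta$, it follows that
\begin{equation}\label{E:DOM}
  \bar f^{\otimes m}\big(\theta+(x,v)\big)
  \LS Ca(x+x_\theta)\,e^{-\beta|v|^2}e^{-\beta e(\theta)}.
\end{equation}
The central object of the proof is the random function
\begin{equation}\label{E:G}
  g^N_m(t,x+tv,v):=\int\ONE\big[b(\eta)<t\LS\tau(\eta,\omega)\big]\,
    \bar f^{\otimes m}(\eta)\,\kappa_m(d\theta),
\end{equation}
where $\eta=\theta+(x,v)$. We establish its properties in five lemmas.

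\begin{lemma}\label{L:BOUND}
For all $\gamma>0$ and $m\LS M$ we have
$$
  I_m:=\int_{\{b\LS T\}}e^{-\gamma e(\theta)}\,\kappa_m(d\theta)\LS C_\gamma.
$$
The total mass of $\nu$ is at most $C$. For every $\omega$, the function
$\ONE_{[0,T]}(t)g^N_m$ satisfies \eqref{E:CLASS}, and
$\int g^N_m\,dx\LS Ce^{-\beta|v|^2}$ for $t\LS T$.
\end{lemma}

\begin{proof}
We have $I_1=1$. For $m\GS2$ we use \eqref{E:REC} with $\bar f$ replaced by
$1$. Let $F(\eta):=e^{-\gamma e(\eta)}$ if $b(\eta)\LS T$ and the final ball is
born with center in $[0,1)^d$, and $F(\eta):=0$ otherwise. The left-hand side
equals $(\pi/m\gamma)^{d/2}I_m$. Under \eqref{E:TREE} the final balls of
$\eta_1,\eta_2$ have an impact at time $b(\eta)$. By \eqref{E:FLUX} and
$N\EPS^{d-1}=\lambda$, the right-hand side is at most
$$
  \frac T2\sum_{k+l=m}I_kI_l\iint B_{kl}(v-w)
    e^{-\gamma(k|v|^2+l|w|^2)}\,dv\,dw.
$$
The first claim follows by induction. Together with \eqref{E:DOM} it gives all
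the other bounds except the last one in \eqref{E:CLASS}. For that one, note
that each tree contributes to $\ONE_{[0,T]}g^N_m$ during an interval $J$, and
that the symmetric difference of $J$ and $J-s$ has length at most $2|s|$.
\end{proof}

\begin{lemma}\label{L:RARE}
The following estimates hold, where $\omega$ is any fixed configuration.
\begin{enumerate}[\upshape(a)]
\item If $s\in[0,T]$ is a measurable function of the shape of $\eta$, then
$\nu\{\tau(\eta,\omega)=s\}\LS CW(\omega)$.
\item We have $\nu\{b(\eta)<\tau(\eta,\omega)\in E(\omega)\}\LS CW(\omega)$.
\item For $P\GS1$, consider the trees with $b(\eta)<\tau(\eta,\omega)\LS T$ and
$\tau(\eta,\omega)\notin E(\omega)$ that touch, at this time, a particle of
$\omega$ of mass greater than $P$. Their $\nu$-measure is at most
$C\EPS^{d-1}P^{-1/d}\sum_{(y,w)\in\omega}(1+|w|)$.
\item We have $(\nu\otimes\nu)\{\tau(\eta,\eta')\LS T\}\LS C\EPS^{d-1}$.
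\item Let $\mathcal R(\eta,\eta')$ be the number of impacts of the two final
balls at times $t\LS T$ with $t>\max\{b(\eta),b(\eta'),\tau(\eta,\eta')\}$.
Then $N\iint\mathcal R\,d\nu\,d\nu\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $\eta=\theta+(x,v)$ and $\eta'=\theta'+(y,w)$, and we use
\eqref{E:SHAPE}, \eqref{E:DOM}, and Lemma~\ref{L:BOUND} throughout. Fewer than
$2M$ particles occur in the evolution of a shape $\theta$, and their speeds are
at most $e(\theta)^{1/2}$.
\medskip

{\bf Step~1.} For (a)--(d) we estimate the measure of the admissible $x$, with
all other variables fixed. In (a), the point $x$ lies in one of at most $2M$
translates of $K^M_s(\omega)$, and Lemma~\ref{L:VOL} applies.

In (b), let $k=|\eta|$ and $s=\tau(\eta,\omega)$. Then $x+sv\in K^k_s(\omega)$.
The final ball cannot overlap the interior of a ball of $K_{s-}(\omega)$, since
otherwise there would be a contact before time $s$. Up to a null set we thus
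have $x+sv\in K^k_s(\omega)\setminus K^k_{s-}(\omega)$. We sum over
$s\in E(\omega)$ and use Lemma~\ref{L:VOL}.

In (c), the contact is an impact with a freely moving particle, of mass $l>P$
and velocity $w$. We have $\sigma_{kl}\LS CP^{-1/d}l$. By \eqref{E:FLUX}, the
admissible $x$ have measure at most
$$
  C\EPS^{d-1}P^{-1/d}(1+|v|)\int_0^T\sum l\,(1+|w|)\,dt,
$$
where the sum runs over the particles of $\omega$ at time $t$. This sum does
not increase in a merging.

In (d), the point $x$ lies within $C\EPS$ of one of at most $4M^2$ segments,
each of length at most $T(|v|+|w|+e(\theta)^{1/2}+e(\theta')^{1/2})$.
\medskip

{\bf Step~2.} For (e) we replace $y$ by $(t,n)$, using \eqref{E:FLUX}. This
absorbs the factor $N$. The condition $\tau(\eta,\eta')<t$ then does not depend
on $x$, so we can integrate $a(x+x_\theta)$. For masses $k,l\LS M$, it remains
to show that the set
$$
  \big\{\max\{b(\theta),b(\theta')\}<t\LS T,\ \ \tau(\eta,\eta')<t\big\}
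$$
is small with respect to the measure
$$
  \big((v-w)\cdot n\big)_+e^{-\beta(|v|^2+|w|^2+e(\theta)+e(\theta'))}
  \,dn\,dt\,dv\,dw\,\kappa_k(d\theta)\,\kappa_l(d\theta').
$$
We discard the part where one of $|v|^2,|w|^2,e(\theta),e(\theta')$ exceeds
$R^2$. By Lemma~\ref{L:BOUND} with $\gamma=\beta/2$, its measure tends to zero
as $R\to\infty$, uniformly in $N$. For $0<r\LS1/(8R)$ we also discard the part
where $t\LS\max\{b(\theta),b(\theta')\}+r$, which has measure at most $Cr$.

On the rest, each tree is a single ball during $[t-r,t)$. The relative position
at time $s$ is $\EPS(r_k+r_l)n+(t-s)(v-w)$, whose length exceeds
$\EPS(r_k+r_l)$ and is at most $1/2$. So the earlier contact occurs at a time
$s\LS t-r$. It involves two particles with centers $x+sv+p(s)$ and
$y+sw+p'(s)$, where $p,p'$ are affine functions determined by the shapes. With
$q:=p'-p$ and $\dot q$ its slope, the contact implies
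$$
  \big|q(t)+(t-s)(v-w-\dot q)\big|\LS C\EPS.
$$
On the torus this holds for some lift of $q(t)$ of length at most $4RT+1$, and
the number of such lifts is at most $C_R$. Therefore $w$ lies within $C\EPS/r$
of one of at most $C_R$ sets $v-\dot q+\R q(t)$. These are lines or points, and
they do not depend on $w$. The admissible $w$ have measure at most
$C_R(\EPS/r)^{d-1}$. We let $N\to\infty$, then $r\to0$, then $R\to\infty$.
\end{proof}

For a tree $\eta\subset\omega$ put $\tau_\eta:=\tau(\eta,\omega\setminus\eta)$.
We call $\eta$ \emph{isolated} if $\tau_\eta>b(\eta)$. By Lemma~\ref{L:LOCAL},
an isolated tree is a particle in the evolution of $\omega$, created at time
$b(\eta)$. We call $\eta$ \emph{good} if it is isolated and
$\tau_\eta\notin E(\omega\setminus\eta)$. In this case no two particles of
$\omega\setminus\eta$ intersect at time $\tau_\eta$. A good tree with
$\tau_\eta<\infty$ therefore disappears exactly at time $\tau_\eta$, by merging
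with a freely moving particle of $\omega\setminus\eta$. All other particles of
mass at most $M$ that are present at some time in $[0,T]$ are called
\emph{bad}.

\begin{lemma}\label{L:BAD}
The expected number of bad particles is $o(N)$. The expected number of mergings
in $[0,T]$ between a particle of mass at most $M$ and one of mass greater than
$P$ is at most $CP^{-1/d}N+o(N)$.
\end{lemma}

\begin{proof}
Call a tree $\eta\subset\omega$ \emph{exceptional} if $\tau_\eta\GS b(\eta)$
but $\eta$ is not good. By \eqref{E:MECKE}, \eqref{E:EW}, and
Lemma~\ref{L:RARE}(a),(b), the expected number of exceptional trees is $o(N)$.
Every monomer is good or exceptional.

Suppose that a particle $\eta$ of mass at most $M$ is created at time $t\LS T$
from good particles $\eta_1,\eta_2$. Then $b(\eta_i)<\tau_{\eta_i}=t$. By
Lemma~\ref{L:LOCAL}, before time $t$ the evolution of $\omega$ has no contact
between any two of the groups $\eta_1$, $\eta_2$, and $\omega\setminus\eta$.
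The same lemma then gives $\tau_\eta\GS t$ and $\tau(\eta_1,\eta_2)=t$. So
$\eta$ is a tree with $b(\eta)=t$, and it is good or exceptional.

It follows that every bad particle is an exceptional tree or descends from one.
A particle has fewer than $M$ descendants of mass at most $M$, which proves the
first claim. In the second claim the particle of mass at most $M$ is either bad
or good, and the good ones are counted by \eqref{E:MECKE} and
Lemma~\ref{L:RARE}(c).
\end{proof}

The next lemma removes the expectations from \eqref{E:MECKE}.

\begin{lemma}\label{L:LLN}
Let $\phi(\eta,s)$ be measurable and bounded uniformly in $N$. Suppose that it
vanishes for $s\LS b(\eta)$ and does not depend on $s$ for $s>T$. Let
$$
  F:=\frac1N\sum_{\text{\upshape trees }\eta\subset\omega}\phi(\eta,\tau_\eta),
  \qquad
  G:=\int\phi\big(\eta,\tau(\eta,\omega)\big)\,\nu(d\eta).
$$
Then $\E(F-G)^2\to0$ as $N\to\infty$.
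\end{lemma}

\begin{proof}
Put $u(\eta,\omega):=\phi(\eta,\tau(\eta,\omega))$.
\medskip

{\bf Step~1.} Only isolated trees contribute to $F$. They are particles of
$\omega$, so there are at most $2|\omega|$ of them and any two are nested or
disjoint. Each one meets at most $3M$ others. The pairs that are not disjoint
thus contribute $O(1/N)$ to $\E F^2$. The Mecke formula gives
\begin{align*}
  \E F^2&=\E\iint u(\eta,\omega\cup\eta')\,u(\eta',\omega\cup\eta)
    \,d\nu\,d\nu+O(1/N),\\
  \E FG&=\E\iint u(\eta,\omega)\,u(\eta',\omega\cup\eta)\,d\nu\,d\nu.
\end{align*}
We use the second identity twice, once with $\eta$ and $\eta'$ exchanged, and
obtain
\begin{multline}\label{E:VAR}
  \E(F-G)^2=O(1/N)\\
  +\E\iint\big(u(\eta,\omega\cup\eta')-u(\eta,\omega)\big)
    \big(u(\eta',\omega\cup\eta)-u(\eta',\omega)\big)\,d\nu\,d\nu.
\end{multline}

{\bf Step~2.} By Lemma~\ref{L:RARE}(d) we may assume that
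$\tau(\eta,\eta')>T$. Let $s:=\tau(\eta,\omega)$ and $s':=\tau(\eta',\omega)$.
If $s'>\min\{s,T\}$, then Lemma~\ref{L:LOCAL} gives
$$
  K_t(\omega\cup\eta')=K_t(\omega)\cup K_t(\eta')
  \quad\text{for all $t\LS\min\{s,T\}$.}
$$
So $\tau(\eta,\omega\cup\eta')$ equals $s$ if $s\LS T$, and exceeds $T$
otherwise. In both cases the first factor in \eqref{E:VAR} vanishes. In the same
way, the second factor vanishes if $s>\min\{s',T\}$. Only the case $s=s'\LS T$
remains. For fixed $\omega$ and $\eta'$, it occurs on a set of $\eta$ of
measure at most $CW(\omega)$, by Lemma~\ref{L:RARE}(a). We conclude with
\eqref{E:EW}.
\end{proof}

\begin{remark}
Adding one tree may change the later evolution of $\omega$ completely, and we
have no estimate of this change. None is needed: of the two trees in
\eqref{E:VAR}, the one that touches $\omega$ first cannot have been influenced
by the other. This is why the argument has no restriction on time.
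\end{remark}

We define the empirical collision measure $q^N$ by
$$
  \langle q^N,\psi\rangle:=\frac1N\sum
    \big(\psi(t,x,v,k,w,l)+\psi(t,y,w,l,v,k)\big).
$$
The sum runs over all mergings, with $t$ the time and $(x,v,k)$, $(y,w,l)$ the
states of the partners. We compare $q^N$ with the product measure $p^N$ given
by
\begin{multline*}
  \langle p^N,\psi\rangle:=\lambda\sum_{k,l}\sigma_{kl}
    \int\psi\,\big((v-w)\cdot n\big)_+\,g^N_k(t,x,v)\\
  \times g^N_l\big(t,x+\EPS(r_k+r_l)n,w\big)\,dn\,dv\,dw\,dx\,dt.
\end{multline*}

\begin{lemma}[Molecular Chaos]\label{L:CHAOS}
Let $\varphi\in C_c(Z)$ vanish for $m>M$. Let $\psi$ be bounded and measurable,
and zero unless $t\LS T$ and $k+l\LS M$. Then
$$
  \int_0^T\langle\mu^N_t-g^N(t),\varphi\rangle\,dt\longrightarrow0,
  \qquad
  \langle q^N-p^N,\psi\rangle\longrightarrow0
  \quad\text{in probability.}
$$
\end{lemma}

\begin{proof}
For the first claim we apply Lemma~\ref{L:LLN} to
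$$
  \phi(\eta,s):=\int_0^T\ONE[b(\eta)<t\LS s]\,\varphi(x+tv,v,|\eta|)\,dt,
  \qquad\eta=\theta+(x,v).
$$
Then $G=\int_0^T\langle g^N(t),\varphi\rangle\,dt$. The sum $F$ differs from
$\int_0^T\langle\mu^N_t,\varphi\rangle\,dt$ only through bad particles, which
are negligible by Lemma~\ref{L:BAD}.

For the second claim, let $\Psi(\eta)$ be the sum of the two values of $\psi$
at the last merging of the tree $\eta$, with $\Psi:=0$ for monomers. We take
$\phi(\eta,s):=\Psi(\eta)\ONE[s>b(\eta)]$. A merging that is counted in
$\langle q^N,\psi\rangle$ but not in $F$ creates a bad particle. Hence
$\langle q^N,\psi\rangle-G\to0$ in probability.

By Lemma~\ref{L:RARE}(a) we may replace the condition
$\tau(\eta,\omega)>b(\eta)$ in $G$ by $\tau(\eta,\omega)\GS b(\eta)$. Since
$K_t(\eta)=K_t(\eta_1)\cup K_t(\eta_2)$ for $t<b(\eta)$, the new condition says
that $\tau(\eta_i,\omega)\GS b(\eta)$ for both $i$. Put
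$J_i:=(b(\eta_i),\tau(\eta_i,\omega)]$. By \eqref{E:REC}, the modified integral
equals
$$
  N\iint\psi\,\ONE\big[\tau(\eta_1,\eta_2)\in J_1\cap J_2\big]
    \,\nu(d\eta_1)\,\nu(d\eta_2),
$$
where $\psi$ is evaluated at the impact at time $\tau(\eta_1,\eta_2)$. Every
impact of the final balls at any other time in $J_1\cap J_2\cap[0,T]$ is
counted by $\mathcal R(\eta_1,\eta_2)$. By Lemma~\ref{L:RARE}(e), the last
expression differs by $o(1)$ from
$$
  N\iint\sum_{\text{impacts}}\psi\,\ONE[t\in J_1]\,\ONE[t\in J_2]
    \,\nu(d\eta_1)\,\nu(d\eta_2).
$$
The impacts depend only on the masses and the lines of the two final balls. We
can therefore integrate over the two shapes separately, which produces $g^N_k$
and $g^N_l$ by \eqref{E:G}. Then \eqref{E:FLUX} turns the result into
$\langle p^N,\psi\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
Suppose that, for some $\delta>0$ and along a sequence $N\to\infty$, the event
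\begin{equation}\label{E:FAR}
  \inf_{f\in\SOL}\DIST(\mu^N,f)>\delta
\end{equation}
has probability at least $\delta$. With $\inf\emptyset=\infty$, this includes
the case that $\SOL$ is empty. We derive a contradiction in three steps.
\medskip

{\bf Step~1.} Let $H^N_j$ be $1/N$ times the number of mergings in $[0,j]$
between a particle of mass at most $j$ and one of mass greater than $P_j$. By
Lemma~\ref{L:BAD} and Markov's inequality, we can choose $P_j\GS j$ such that
$$
  \limsup_{N\to\infty}\PP(H^N_j>1/j)<2^{-j-1}\delta.
$$
Let $\bar\mu^N$ be the empirical measure of the monomers before any merging,
and for $\varphi\in C^1_c(Z)$ define
$$
  \psi_\varphi(x,v,k,w,l):=\frac12\varphi\Big(x,\frac{kv+lw}{k+l},k+l\Big)
    -\varphi(x,v,k).
$$
By the law of large numbers and Lemma~\ref{L:CHAOS}, the following countably
many quantities tend to zero in probability. Here $\varphi$ ranges over the
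sequence $(\varphi_j)$, the times $0\LS s<t$ are rational, $P\in\N$, and $\Phi$
is as in \eqref{E:MOM}:
\begin{gather*}
  \langle\bar\mu^N,\varphi\rangle-\int\bar f\varphi(\cdot,1),\qquad
  \langle\bar\mu^N,\Phi\rangle-\int\bar f\Phi,\qquad
  \int_0^t\langle\mu^N_r-g^N(r),\varphi\rangle\,dr,\\
  \big\langle q^N-p^N,\ONE_{[s,t]}\ONE[k,l\LS P]\big\rangle,\qquad
  \big\langle q^N-p^N,\ONE_{[0,t]}\ONE[k,l\LS P]\psi_\varphi\big\rangle.
\end{gather*}
Enumerate them. For each $i$ and all large $N$ in the sequence, it happens with
positive probability that \eqref{E:FAR} holds, that $H^N_j\LS1/j$ for all
$j\LS i$, and that the first $i$ quantities are at most $1/i$ in modulus. We can
thus select a \emph{deterministic} sequence of configurations that satisfy
\eqref{E:FAR}, along which all these quantities tend to zero and
$\limsup H^N_j\LS1/j$ for every $j$. In particular, $|\omega|/N$ is bounded.
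\medskip

{\bf Step~2.} Let $\varphi\in C^1_c(Z)$ vanish for $m>j$, and let $s<t\LS j$ be
rational. The oscillation of $\langle\mu^N,\varphi\rangle$ on $[s,t]$ is at
most
$$
  C_\varphi\Big(t-s+\big\langle q^N,\ONE_{[s,t]}\ONE[k,l\LS P_j]\big\rangle
    +H^N_j\Big).
$$
By Step~1 and Lemma~\ref{L:BOUND}, its upper limit is at most
$C_\varphi(C_j(t-s)+1/j)$. Since $j$ can be taken arbitrarily large, the
Arzel\`a--Ascoli argument gives a subsequence along which $\mu^N_t$ converges
vaguely, locally uniformly in $t$, to a vaguely continuous curve $f(t)$.

By Lemma~\ref{L:BOUND} we may assume that each $g^N_m$ converges weak* on
bounded time intervals, and by Step~1 the limit is $f_m$. In particular
$f_m(t)$ is a function bounded by $C_{m,T}e^{-\beta|v|^2}$, first for a.e.\
$t\LS T$ and then for all by continuity. For convex $\Phi$, the sum of
$m\Phi(v)$ over the particles does not increase in a merging. This gives
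\eqref{E:MOM}.
\medskip

{\bf Step~3.} From the definition of the dynamics we have
\begin{multline*}
  \langle\mu^N_t,\varphi\rangle-\langle\bar\mu^N,\varphi\rangle
  -\int_0^t\langle\mu^N_s,v\cdot\nabla_x\varphi\rangle\,ds\\
  =\langle q^N,\ONE_{[0,t]}\psi_\varphi\rangle+O(\EPS|\omega|/N).
\end{multline*}
The error comes from the displacement of the center in a merging. Take
$\varphi$ from the dense sequence, $t$ rational, and $j$ large. Inserting the
factor $\ONE[k,l\LS P_j]$ changes the right-hand side by at most
$C_\varphi H^N_j$. We may then replace $q^N$ by $p^N$ and apply
Proposition~\ref{P:AV} on $[0,t]$. Finally we let $j\to\infty$, using
\eqref{E:MOM} and dominated convergence. The result is
\begin{multline*}
  \langle f(t),\varphi\rangle-\int\bar f\varphi(\cdot,1)
  -\int_0^t\langle f(s),v\cdot\nabla_x\varphi\rangle\,ds\\
  =\sum_{k,l}\int_0^t\!\!\int\psi_\varphi\,B_{kl}(v-w)
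    f_k(s,x,v)f_l(s,x,w)\,dv\,dw\,dx\,ds.
\end{multline*}
By density this holds for all $t$ and all $\varphi\in C^1_c(Z)$. It is the weak
form of \eqref{E:SB} with the required initial data. As the right-hand side of
\eqref{E:SB} is integrable, Duhamel's formula shows that $f_m$ is continuous in
$L^1(\Gamma)$. Thus $f\in\SOL$ and $\DIST(\mu^N,f)\to0$, which contradicts
\eqref{E:FAR}.
\end{proof}

\section{Uniqueness}\label{S:U}

Let $\alpha:=1-1/d$. We call $f\in\SOL$ \emph{regular} on $[0,T]$ if the
function
$$
  \Lambda(t):=\ESSSUP_{x\in\Omega}\sum_mm^{1+\alpha}\int(1+|v|)f_m(t,x,v)\,dv
$$
is integrable on $[0,T]$. The proof below compares solutions from one side and
uses the total mass for the other side, an idea that appears in the spatially
homogeneous theory of Norris \cite{No}.

\begin{theorem}[Weak-Strong Uniqueness]\label{T:UNIQ}
If $f\in\SOL$ is regular on $[0,T]$, then it conserves mass on $[0,T]$ and
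every element of $\SOL$ coincides with it there. Consequently,
$$
  \sup_{t\LS T}|\langle\mu^N_t-f(t),\varphi\rangle|\longrightarrow0
  \quad\text{in probability, for all $\varphi\in C_c(Z)$.}
$$
A regular solution exists in each of the following cases:
\begin{enumerate}[\upshape(i)]
\item $\lambda\|a\|_\infty T\LS c$, where $c>0$ depends only on $d$ and
$\beta$;
\item $\Omega=\T^d$, the function $\bar f$ does not depend on $x$, and $T$ is
arbitrary.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove uniqueness first and then treat the two cases.
\medskip

{\bf Step~1.} Since $B_{kl}(v-w)\LS Ck^\alpha l^\alpha(1+|v|)(1+|w|)$, every
sequence $h\GS0$ satisfies
\begin{equation}\label{E:BIL}
  \sum_{k,l}\int l\,B_{kl}\,h_k(v)f_l(w)\,dv\,dw\,dx
  \LS C\Lambda(t)\sum_kk\int_\Gamma(1+|v|)h_k.
\end{equation}
With $h=f$, this shows that the gain and loss terms for $f$, multiplied by $m$
and summed, are integrable on $[0,T]\times\Gamma$. Their integrals cancel, so
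$f$ conserves mass.

Let $\tilde f\in\SOL$ and put $h:=(f-\tilde f)_+$ and $u:=(\tilde f-f)_+$. By
\eqref{E:MOM},
$$
  \sum_mm\int_\Gamma u_m(t)\LS\sum_mm\int_\Gamma h_m(t)=:Y(t).
$$
From $\tilde f\GS f-h\GS0$ we get
$Q_m(f,f)-Q_m(\tilde f,\tilde f)\LS2Q_m(f,h)$. On the set where $h_m>0$ we also
have $\tilde f_mL_m(\tilde f)-f_mL_m(f)\LS-h_mL_m(f)+f_mL_m(u)$. The chain rule
along characteristics gives
$$
  (\partial_t+v\cdot\nabla_x)h_m\LS2Q_m(f,h)-h_mL_m(f)+f_mL_m(u).
$$
We multiply by $m$, sum, and integrate. All terms are finite, by \eqref{E:BIL}
and $h\LS f$. The first two terms combine to the left-hand side of
\eqref{E:BIL}, and the third is the same expression with $u$ in place of $h$.
Splitting at $|v|=R\GS1$ and using \eqref{E:MOM}, we find
$$
  Y(t)\LS C\int_0^t\Lambda(s)\big(RY(s)+e^{-\beta R^2/4}\big)\,ds.
$$
Gronwall's inequality yields $Y\LS Ce^{CR-\beta R^2/4}$. Letting $R\to\infty$
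gives $h=u=0$. The convergence of $\mu^N$ now follows from
Theorem~\ref{T:MAIN}.
\medskip

{\bf Step~2.} Let $\gamma_m(v):=(m\beta/\pi)^{d/2}e^{-m\beta|v|^2}$. If $v,w$
are independent with densities $\gamma_k,\gamma_l$ and $m=k+l$, then
$(kv+lw)/m$ has density $\gamma_m$ and is independent of $v-w$. The mean of
$B_{kl}(v-w)$ is at most $C_0\lambda(m-1)$, with $C_0=C_0(d,\beta)$. We drop
the loss term in \eqref{E:SB} and obtain by induction, for every $f\in\SOL$,
\begin{equation}\label{E:CAT}
  f_m\LS A_mt^{m-1}\gamma_m,
  \quad\text{where}\quad A_m:=C_0\lambda\sum_{k+l=m}A_kA_l
\end{equation}
for $m\GS2$ and $A_1:=(\pi/\beta)^{d/2}\|a\|_\infty$. This is the recursion of
the Catalan numbers, so $A_m\LS A_1(4C_0\lambda A_1)^{m-1}$. Since $\SOL$ is
not empty, (i) follows.
\medskip

{\bf Step~3.} In case (ii) we replace $B_{kl}$ by $\min\{B_{kl},j\}$ and look
for a solution that does not depend on $x$. This is an ordinary differential
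equation with a bounded quadratic right-hand side, in the Banach space with
norm $\sum_m\int(m^2+me^{\beta|v|^2/2})|f_m|\,dv$. Its local solution is
nonnegative, by induction on $m$, and satisfies \eqref{E:MOM} and
\eqref{E:CAT}. Let $M_2:=\sum_mm^2\int f_m\,dv$. Using
$\sigma_{kl}\LS C(k^\alpha+l^\alpha)$, then \eqref{E:MOM} and H\"older's
inequality, we get
$$
  \dot M_2\LS C\Lambda
  \LS CM_2^\alpha\Big(\sum_mm\int(1+|v|)^df_m\,dv\Big)^{1/d}
  \LS CM_2^\alpha.
$$
So the solution is global, and $\Lambda$ is bounded on bounded intervals,
uniformly in $j$. On such intervals each $f_m$ is also Lipschitz in time with
values in $L^1$, uniformly in $j$. By \eqref{E:CAT}, a subsequence converges
weakly in $L^1(\R^d)$ for all $m$ and $t$. The products $f_k(t,v)f_l(t,w)$ then
converge weakly as well, and large masses and velocities are controlled by
\eqref{E:MOM}. The limit belongs to $\SOL$, and it is regular by Fatou's lemma.
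\end{proof}

\section{Failure of the Sticky Limit}\label{S:F}

We return to \eqref{E:PGD} with $\Omega=\R^d$, and we no longer assume the
Boltzmann--Grad scaling. Write $x=(x_1,y)\in\R\times\R^{d-1}$. Fix smooth
probability densities $\RHO_1$ and $\RHO_\perp$, supported in the unit balls of
$\R$ and $\R^{d-1}$, with $\RHO_1$ even. For $D\GS8$ let
\begin{equation}\label{E:SLABS}
  \bar\RHO(x):=\tfrac12\big(\RHO_1(x_1)+\RHO_1(x_1-D)\big)\RHO_\perp(y),
  \qquad\bar v(x):=(u(x_1),y),
\end{equation}
where $u$ is smooth, $u(x_1)=-x_1$ on $[-1,1]$, and $u=-1$ on $[D-1,D+1]$. The
first slab collapses to a sheet at time $1$, and the second slab then runs into
it. Both expand in the transverse directions.

These data have an explicit sticky solution. Let
$X_t:=\mathsf{P}_{\mathcal C}(\mathrm{id}+tu)$, where the projection is taken
in $L^2$ of the first marginal of $\bar\RHO$. By \cite{NS,CSW} this map
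transports a weak solution of \eqref{E:PGD} on the line, whose trajectories
stay together once they meet. The map $y\mapsto(1+t)y$ is injective and
transports a smooth solution on $\R^{d-1}$. Their product $(X_t(x_1),(1+t)y)$
therefore transports a sticky solution $(\RHO_t,v_t)$ on $\R^d$.

The mean of $\mathrm{id}+tu$ is $(D-t)/2$. For $t\GS D+2$, the deviation from
this mean equals $(1-t)x_1+(t-D)/2$ on the first slab and is nonpositive on the
second. Its integral over every half-line $(-\infty,s]$ is thus nonnegative, so
its scalar product with every monotone map is nonpositive. It follows that
$X_t$ is constant:
\begin{equation}\label{E:SHEET}
  \RHO_t\big(\{x_1=(D-t)/2\}\big)=1\quad\text{for $t\GS D+2$.}
\end{equation}

We now take a Poisson process with intensity $N\bar\RHO$ and give the monomer
at $x$ the velocity $\bar v(x)$. Let $\RHO^N_t:=N^{-1}\sum m\delta_x$ be the
mass distribution of the particles at time $t$. The next result says that most
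of the second slab passes through the sheet.

\begin{theorem}[Failure of the Sticky Limit]\label{T:FAIL}
Let $d\GS2$ and $0<\delta\LS1/8$, and let $D$ be sufficiently large. For every
choice of radii $\EPS=\EPS(N)$ with $N\EPS^d\to0$, and for every $t\GS D$,
$$
  \liminf_{N\to\infty}\E\,\RHO^N_t\big(\{x_1\LS D+1-(1-2\delta)t\}\big)
  \GS\tfrac12-\delta.
$$
In particular, if $t>2D+4$, then no subsequence of $\RHO^N_t$ converges weakly
in probability to the sticky solution $\RHO_t$.
\end{theorem}

\begin{proof}
The center of a particle $\eta$ at time $t$ is the mean of $x+t\bar v(x)$ over
its monomers. In particular its transverse position is $(1+t)y(\eta)$, where
$y(\eta)$ is the mean of the initial transverse positions. We write $r_\eta$
for $r_{|\eta|}$. The monomers of the two slabs form independent Poisson
processes $\omega_1$ and $\omega_2$. We may assume that
$\EPS|\omega_1\cup\omega_2|^{1/d}\LS1/4$, so that all radii are at most $1/4$.
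Indeed, the complementary event contributes $O(N^2\EPS^d)=o(N)$ to the expected
number of monomers.
\medskip

{\bf Step~1.} Attach a vector to each monomer, and let $c(\eta)$ be its mean
over $\eta$. Suppose that $\zeta$ is formed from particles $\eta_i$ by mergings
in which the partners $\eta,\eta'$ always satisfy
$|c(\eta)-c(\eta')|\LS\hat\EPS(r_\eta+r_{\eta'})$. We claim that
\begin{equation}\label{E:SPREAD}
  \sum_i|\eta_i|\,|c(\eta_i)-c(\zeta)|^2\LS2d\,\hat\EPS^2r_\zeta^2\,|\zeta|.
\end{equation}
A merging of masses $p\GS q$ adds $\frac{pq}{p+q}|c(\eta)-c(\eta')|^2$ to the
sum of squared deviations. By convexity of $p\mapsto p^{1+2/d}$, this is at most
$$
  4\hat\EPS^2qp^{2/d}
  \LS2d\,\hat\EPS^2\big((p+q)^{1+2/d}-p^{1+2/d}-q^{1+2/d}\big).
$$
Summing over the mergings gives \eqref{E:SPREAD}.
\medskip

{\bf Step~2.} Let $\omega_2$ evolve alone. Distances between its particles do
not decrease during free motion, so mergings occur only at time $0$. Consider a
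resulting particle of mass $k\GS2$. We apply \eqref{E:SPREAD} to the positions,
with $\hat\EPS=\EPS$. By Chebyshev's inequality, at least $3k/4$ of its
monomers lie within $C\EPS r_k$ of its center. Each of them has, for some
$j\GS1$, at least $j$ other monomers within distance $C\EPS r_j$. By the Mecke
formula, the expected number of monomers with this property is at most
$$
  N\sum_{j\GS1}\frac{(CN\EPS^dj)^j}{j!}
  \LS N\sum_{j\GS1}(CeN\EPS^d)^j=o(N).
$$
So, in expectation, all but $o(N)$ monomers of $\omega_2$ remain single.
\medskip

{\bf Step~3.} Let $\omega_1$ evolve alone. At time $1$ its balls are disjoint
and all their centers lie in $\{x_1=0,\ |y|\LS2\}$. Comparing cross sections,
we find
$$
  \sum_\eta(\EPS r_\eta)^{d-1}\LS3^{d-1}
  \quad\text{whenever $\EPS|\omega_1|^{1/d}\LS1/4$.}
$$
The sum does not increase in later mergings. Put $s:=D/2-1$. Up to time $s$,
the centers of $\omega_1$ satisfy $x_1\LS D/2-2$ and those of $\omega_2$
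satisfy $x_1\GS D/2$. Hence $\tau(\omega_1,\omega_2)>s$. With
$\hat\EPS:=\EPS/(1+s)=2\EPS/D$ we define a measure on $\R^{d-1}$ by
$$
  \Sigma:=\sum_\eta(\hat\EPS r_\eta)^{d-1}\delta_{y(\eta)},
$$
where $\eta$ runs over the particles of $\omega_1$ at time $s$. It depends only
on $\omega_1$, and its total mass is at most $(6/D)^{d-1}$.
\medskip

{\bf Step~4.} Call a particle $\zeta$ at time $t$ \emph{loaded} if
$|\zeta\cap\omega_1|\GS\delta|\zeta|$. It is a union of particles $\eta_i$ of
time $s$, and \eqref{E:SPREAD} applies with $c=y$ and the $\hat\EPS$ of Step~3.
Let $R^2:=16d/\delta$, and call $\eta_i$ \emph{central} if
$|y(\eta_i)-y(\zeta)|\LS R\hat\EPS r_\zeta$. The other $\eta_i$ have total mass
at most $\delta|\zeta|/8$. So the central particles from $\omega_1$ have total
mass at least $\delta|\zeta|/2$. Since $r_{\eta_i}^{d-1}\GS|\eta_i|/r_\zeta$,
they contribute at least $\frac\delta2(\hat\EPS r_\zeta)^{d-1}$ to $\Sigma$.

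Consider a monomer of $\omega_2$ that is single at time $s$ and central in a
loaded particle $\zeta$. Taking $\rho=2R\hat\EPS r_\zeta$, we see that its
initial transverse position lies in
$$
  U:=\Big\{y\colon\Sigma\big(\bar B_\rho(y)\big)
    \GS\tfrac\delta2(2R)^{1-d}\rho^{d-1}\text{ for some $\rho>0$}\Big\}.
$$
The Hardy--Littlewood maximal inequality for measures gives
$|U|\LS C_\delta D^{1-d}$. As $U$ is independent of $\omega_2$, the expected
number of such monomers is at most $C_\delta\|\RHO_\perp\|_\infty D^{1-d}N$.
Altogether, the expected number of monomers of $\omega_2$ in loaded particles
is at most
$$
  \big(\delta/8+C_\delta\|\RHO_\perp\|_\infty D^{1-d}+o(1)\big)N.
$$
This is less than $\delta N$ for large $N$, provided that $D$ is large in terms
of $d$, $\delta$, and $\RHO_\perp$.

The first component of $x+t\bar v(x)$ is at most $1+t$ on the first slab and at
most $D+1-t$ on the second. A particle that is not loaded therefore has its
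center in $\{x_1\LS D+1-(1-2\delta)t\}$. Since $\E|\omega_2|=N/2$, the estimate
follows. For $t>2D+4$ this half-space has positive distance from the plane in
\eqref{E:SHEET}, which proves the last assertion.
\end{proof}

\begin{remark}
The data \eqref{E:SLABS} are special, and we make no claim about generic data.
The obstruction is that a collapsed sheet consists of balls with bounded total
cross section, so that it becomes transparent when it is stretched. The
variables $(\RHO,v)$ do not record this cross section, whereas the mass
variable in \eqref{E:SB} does. We do not identify the limit for
$N\EPS^{d-1}\to\infty$ after the first collapse.
\end{remark}

\end{document}
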